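\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\re}{\operatorname{Re}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}
\title[Peak phenomena and maximality]{Peak phenomena for analytic operator algebras and Arveson's maximality problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The peak set theorem of Amar--Lederer and Ueda is proved, in an arbitrary von Neumann algebra, for every subdiagonal algebra, with no maximality assumption, and for the analytic algebra of every flow. The peak projection can be made null for any given normal state, and we determine exactly when it can be made null for all of them. All these algebras have unique predual and satisfy the F.~and M.~Riesz and Gleason--Whitney theorems. The method also shows that every $\sigma$-weakly closed subdiagonal algebra is maximal, which solves a problem of Arveson from 1967. A commutative example shows that $\sigma$-weak density of $A+A^*$ alone does not give the peak theorem.
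\end{abstract}

\maketitle

\section{Introduction}

Identify $L^\infty(\mathbb{T})$ with the algebra of continuous functions on its spectrum $X$, and carry Lebesgue measure over to $X$. A theorem of Amar and Lederer \cite{AL} says that each closed null subset of $X$ lies in a null peak set for $H^\infty(\mathbb{D})$. Ueda \cite{U} found a non-commutative version. If $A$ is a subdiagonal algebra in a von Neumann algebra $M$ whose expectation preserves a faithful normal tracial state, then every singular state of $M$ is concentrated on a peak projection for $A$ that vanishes on all normal states. He deduced that $A$ has unique predual, extending Ando's theorem \cite{An}, and that it satisfies general F.~and M.~Riesz and Gleason--Whitney theorems.

We deal with two classes of algebras. Let $M$ be any von Neumann algebra. A \emph{subdiagonal algebra} in $M$, in the sense of Arveson \cite{Ar}, is a $\sigma$-weakly closed unital subalgebra $A$ such that
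\begin{itemize}
\item there is a faithful normal conditional expectation $E:M\to D:=A\cap A^*$ which is multiplicative on $A$;
\item $A+A^*$ is $\sigma$-weakly dense in $M$.
\end{itemize}
It is \emph{maximal} if no larger algebra is subdiagonal with respect to $E$. Secondly, a \emph{flow} on $M$ is a $\sigma$-weakly continuous action $\alpha$ of $\R$ by $*$-automorphisms. Its \emph{analytic algebra} $H^\infty(\alpha)$ consists of those $x\in M$ for which $t\mapsto\omega(\alpha_t(x))$ belongs to the Hardy algebra $H^\infty(\R)$ of the upper half plane for every normal functional $\omega$; see Loebl and Muhly \cite{LM}. Such an algebra need not be subdiagonal. Examples are the nest subalgebras given by inner flows, and the algebras of non-singular flows with no invariant measure.

The strongest earlier form of Ueda's theorem that we know is due to Blecher and Labuschagne \cite{BL18}, who proved it for \emph{maximal} subdiagonal algebras in \emph{$\sigma$-finite} von Neumann algebras. Their proof uses Haagerup's reduction theorem and the Hilbert transform. They also found a set-theoretic obstruction in the non-$\sigma$-finite case, already for $A=M$, which was analysed further by Blecher and Weaver \cite{BW}. In \cite{BL23} the F.~and M.~Riesz and Gleason--Whitney theorems were carried over to certain increasing limits of such algebras, including the semi-$\sigma$-finite subdiagonal algebras; see also \cite{LX}. The subdiagonal algebras in all these papers are maximal. Arveson asked in \cite{Ar} whether maximality is automatic. Exel \cite{E} proved this in the tracial case, and Ji, Ohwada and Saito \cite{JOS} proved it for $M=B(\cH)$. For $\sigma$-finite $M$, maximality is equivalent to invariance under a suitable modular group by \cite{JOS} and Xu \cite{X}. To our knowledge the general question has remained open.

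Our purpose is to prove the peak theorem for both classes above, in every von Neumann algebra. We show that each closed singular projection lies under a peak projection for $A$ that is null for a prescribed normal state (Theorem \ref{T:main}). For $\sigma$-finite $M$ this contains Ueda's conclusion. For general $M$ we show that Ueda's conclusion holds for $A$ exactly when it holds for $M$, and this happens exactly when an explicit condition on one cardinal is met (Theorem \ref{T:card}). Behind these results is a necessary and sufficient condition for the peak theorem, valid for every $\sigma$-weakly closed unital subalgebra (Proposition \ref{P:crit}). One might hope to cover both classes at once by assuming only that $A+A^*$ is $\sigma$-weakly dense. That is impossible, even in $L^\infty$ of a standard probability space (Theorem \ref{T:ex}).

The main tool is a domination lemma (Lemma \ref{L:dom}), which takes the place of the conjugate function. Its proof follows the Krein--\v{S}mulian approach to the theorem of Hoffman and Rossi \cite{HR}, with resolvents in place of exponentials. For earlier non-commutative Hoffman--Rossi theorems, see \cite{BFZ}. The lemma needs neither $L^p$-spaces nor modular theory, and it leads to a short affirmative solution of Arveson's problem (Theorem \ref{T:max}). We also obtain uniqueness of the predual with no restriction on the size of $M$ (Theorem \ref{T:predual}).

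As in \cite{U}, we write $X^\star$ and $X_\star$ for duals and preduals and reserve $*$ for adjoints. The decomposition of $\nu\in M^\star$ into normal and singular parts is written $\nu=\nu_n+\nu_s$, and $z_s\in M^{\star\star}$ is the central projection supporting the singular functionals; see \cite[Chapter III]{T}. A functional is \emph{normal on $A$} if it agrees on $A$ with an element of $M_\star$. We let $M$ act in standard form on a Hilbert space $\cH$. Thus normal states are vector states, and flows are implemented by strongly continuous unitary groups.

\section{Amar--Lederer Type Result for Subdiagonal and Analytic Algebras}

A projection $q\in M^{\star\star}$ is \emph{closed} if it is the infimum in $M^{\star\star}$ of a decreasing net $(u_i)$ of positive contractions in $M$. In that case $q\le z_s$ if and only if $u_i\searrow0$ in $M$.

\begin{theorem}\label{T:main}
Let $M$ be a von Neumann algebra, and let $A$ be either a subdiagonal algebra in $M$ or the analytic algebra of a flow on $M$. For every closed projection $q\le z_s$ and every normal state $\psi$ there are a contraction $a\in A$ and a projection $p\in M^{\star\star}$ such that
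\begin{itemize}
\item[(2.1.1)] $a^n\to p$ in $\sigma(M^{\star\star},M^\star)$;
\item[(2.1.2)] $q\le p$;
\item[(2.1.3)] $\langle\psi,p\rangle=0$. If $\psi$ is faithful, then $p\le z_s$, that is, $a^n\to0$ in $\sigma(M,M_\star)$.
\end{itemize}
Given a singular $\varphi\in M^\star$, one can choose $q$, and hence $p$, so that $\langle|\varphi|,p\rangle=|\varphi|(1)$.
\end{theorem}

A projection $p$ as in (2.1.1) is called a \emph{peak projection} for $A$. We begin with three standard facts. The second belongs to the theory developed in \cite{H,BR}.

\smallskip\noindent
(a) \emph{Inverses.} Let $x$ belong to a norm closed unital subalgebra $B$ of $M$, and suppose that $\re x\ge h$, where $h\in M$ is positive and invertible. Then $x^{-1}\in B$, and
\begin{equation}\label{inv}
(x^{-1})^*h\,x^{-1}\le\re x^{-1}\le h^{-1},\qquad \|x^{-1}\|\le\|h^{-1}\|.
\end{equation}
Indeed, $\|1-sx\|<1$ for small $s>0$, and $\re x^{-1}=(x^{-1})^*(\re x)x^{-1}$. The other two inequalities hold because $h^{-1/2}xh^{-1/2}$ has real part at least $1$, and so has a contractive inverse.

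\smallskip\noindent
(b) \emph{Peak projections.} For a $\sigma$-weakly closed unital subalgebra $A$ put
\[
\cR(A):=\{r\in A:\|1-2r\|\le1\}.
\]
The defining condition is equivalent to $r^*r\le\re r$, and also to $rr^*\le\re r$. The set $\cR(A)$ is convex and $\sigma$-weakly compact. It contains the positive contractions of $A$, and it contains $(1+f)^{-1}$ whenever $f\in A$ and $\re f\ge0$. For $r\in\cR(A)$ we have $\ker r=\ker r^*=\ker\re r$ in every representation. Von Neumann's inequality for the contraction $1-2r$ gives
\begin{equation}\label{vn}
\|r(1-r)^n\|\le 2^{-n-1}\max_{|z|\le1}|1-z|\,|1+z|^n\longrightarrow0 .
\end{equation}
So $(1-r)^n$ converges strongly to the projection onto $\ker r$. In the universal representation this limit is a peak projection $p(r)\in M^{\star\star}$. Every peak projection has this form: if $a^n\to p$, then $p=p((1-a)/2)$ by the mean ergodic theorem. A projection $q$ satisfies $q\le p(r)$ if and only if $qr=0$, and a state $\varphi$ satisfies $\langle\varphi,p(r)\rangle=1$ if and only if $\varphi(r)=0$. If $P\in M$ is the projection onto the kernel of $r$ in $\cH$, then $\langle\psi,p(r)\rangle=\psi(P)$ for all $\psi\in M_\star$. In particular, $p(r)\le z_s$ if and only if $r$ is injective on $\cH$.

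\smallskip\noindent
(c) \emph{Singular functionals.} A positive $\sigma\in M^\star$ is singular if and only if there is a net of positive contractions $u_i\searrow0$ in $M$ with $\sigma(1-u_i)=0$. Sufficiency is clear. For necessity, let $(1-u_i)$ be an increasing approximate unit of the $C^*$-algebra $\{x:\sigma(x^*x+xx^*)=0\}$. Its supremum in $M$ is a projection which dominates every $\sigma$-null projection. It equals $1$, since by Takesaki's criterion \cite[Theorem III.3.8]{T} each non-zero projection dominates a non-zero $\sigma$-null one. The infimum $q$ of this net in $M^{\star\star}$ is a closed projection with $q\le z_s$ and $\langle\sigma,q\rangle=\sigma(1)$.

An arbitrary singular $\nu$ is a linear combination of four positive singular functionals. Applying the above to their sum and using the Cauchy--Schwarz inequality, we get a closed projection $q\le z_s$ with
\begin{equation}\label{supp}
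\langle\nu,x\rangle=\langle\nu,qx\rangle\qquad(x\in M^{\star\star}).
\end{equation}

The next proposition identifies all the algebras for which Theorem \ref{T:main} is true. The implications (2.2.2)$\Rightarrow$(2.2.3)$\Rightarrow$(2.2.4) follow the arguments of \cite{U,BL07}. The new point is the way back. It is modelled on the duality arguments of abstract Hardy space theory (compare \cite{B}), and it ends with Ueda's use of the resolvent $(1+f)^{-1}$.

\begin{proposition}\label{P:crit}
For a $\sigma$-weakly closed unital subalgebra $A$ of a von Neumann algebra $M$, the following are equivalent.
\begin{itemize}
\item[(2.2.1)] Every state of $M$ that is normal on $A$ is normal.
\item[(2.2.2)] For every closed projection $q\le z_s$ and every normal state $\psi$ there is $r\in\cR(A)$ with $q\le p(r)$ and $\langle\psi,p(r)\rangle=0$.
\item[(2.2.3)] If $\nu\in M^\star$ annihilates $A$, then so do $\nu_n$ and $\nu_s$.
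\item[(2.2.4)] Every norm-preserving extension to $M$ of a normal functional on $A$ is normal.
\end{itemize}
\end{proposition}

\begin{proof}
(2.2.1)$\Rightarrow$(2.2.2). Write $\psi=(\,\cdot\,\xi|\xi)$ and put
\[
Q:=\{\varphi\in M^\star:\varphi\ge0,\ |\varphi(x)|\le\|x\xi\|\text{ for all }x\in A\}.
\]
This set is $\sigma(M^\star,M)$-compact. Each of its elements agrees on $A$ with some $(\,\cdot\,\xi|\eta)$, and hence is normal by (2.2.1). For self-adjoint $u\in M$ let
\[
F(u):=\inf\{\|x\xi\|:x\in A,\ \re x\ge u\}.
\]
The function $F$ is finite and sublinear, and it vanishes on negative elements. Given $u$, the Hahn--Banach theorem provides a real linear $\varphi\le F$ with $\varphi(u)=F(u)$. This $\varphi$ is positive, and $\varphi(\re x)\le\|x\xi\|$ for $x\in A$. So its complexification lies in $Q$, and $F(u)\le\max_{\varphi\in Q}\varphi(u)$.

Let $(u_i)$ be a net defining $q$, so that $u_i\searrow0$ in $M$. Dini's theorem on $Q$ shows that $F(u_i)\to0$. Thus there are $x_n\in A$ and members $v_n$ of the net with
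\[
\re x_n\ge v_n\ge q,\qquad \|x_n\xi\|\le2^{-n}\qquad(n\ge1).
\]
Put $f_N:=\sum_{n\le N}x_n$, $h_N:=\sum_{n\le N}v_n$ and $r_N:=(1+f_N)^{-1}\in\cR(A)$. Let $r\in\cR(A)$ be a $\sigma$-weak cluster point of $(r_N)$. For $N\ge m$ we have $\re(1+f_N)\ge1+h_m$, so $\|h_m^{1/2}r_N\|\le1$ by \eqref{inv}. Since $h_m\in M$, it follows that $\|h_m^{1/2}r\|\le1$. Now $mq\le h_m$ in $M^{\star\star}$, whence $m\|qr\|^2\le1$ for all $m$. Therefore $qr=0$, that is, $q\le p(r)$.

Next, $(1+f_N)\xi$ converges in norm to some $\zeta\in\cH$, and $\|r_N\zeta-\xi\|\le\|\zeta-(1+f_N)\xi\|\to0$. Hence $\xi=r\zeta$ is orthogonal to $\ker r^*=\ker r$. This means that $\langle\psi,p(r)\rangle=0$.

(2.2.2)$\Rightarrow$(2.2.3). Choose $q$ for $\nu_s$ as in \eqref{supp}. Choose a normal state $\psi$ such that $\nu_n$ is a linear combination of positive functionals dominated by $\psi$. Let $p=p(r)$ be given by (2.2.2). For $x\in A$ we have $\langle\nu_n,px\rangle=0$ and $\langle\nu_s,px\rangle=\langle\nu_s,qx\rangle=\nu_s(x)$. Hence $\nu_s(x)=\lim_k\nu((1-r)^kx)=0$, and so $\nu_n(x)=0$ too.

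(2.2.3)$\Rightarrow$(2.2.4). Let $\varphi$ be a norm-preserving extension of $\omega|_A$, where $\omega\in M_\star$. Applying (2.2.3) to $\varphi-\omega$ gives $\varphi_s|_A=0$. Thus $\|\varphi_n\|+\|\varphi_s\|=\|\varphi\|=\|\varphi_n|_A\|\le\|\varphi_n\|$, and $\varphi_s=0$.

(2.2.4)$\Rightarrow$(2.2.1). A state has the same norm as its restriction to $A$.
\end{proof}

Here is the domination lemma. The algebra in it need not have a unit.

\begin{lemma}\label{L:dom}
Let $J$ be a $\sigma$-weakly closed subalgebra of $M$, and let $u\in M$ be self-adjoint. Suppose that $\rho(u)\le0$ for every positive normal functional $\rho$ vanishing on $J$. Then for each $\varepsilon>0$ there is $a\in J$ with $u\le\re a+\varepsilon1$.
\end{lemma}

\begin{proof}
Let $C$ be the set of self-adjoint elements that satisfy the conclusion for every $\varepsilon>0$. It is a convex cone containing $\re J$ and all negative elements. So a hermitian normal functional which is non-positive on $C$ is positive and vanishes on $J$. By the separation theorem it suffices to prove that $C$ is $\sigma$-weakly closed. By the Krein--\v{S}mulian theorem we need only consider a net $u_i\in C$ with $\|u_i\|\le1$ which converges $\sigma$-weakly to some $v$.

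Fix $0<t\le1/4$, put $v_i:=u_i-t1$, and choose $a_i\in J$ with $\re a_i\ge v_i$. We have no bound on $\|a_i\|$, but $\re(1+ta_i)\ge1+tv_i\ge1/2$. By (a), applied to $J+\mathbb{C}1$, the element
\[
b_i:=a_i(1+ta_i)^{-1}=t^{-1}\bigl(1-(1+ta_i)^{-1}\bigr)
\]
lies in $J$ and satisfies $\|b_i\|\le3/t$. Moreover, \eqref{inv} and $\|v_i\|\le5/4$ give
\[
\re b_i\ge t^{-1}\bigl(1-(1+tv_i)^{-1}\bigr)=v_i-tv_i^2(1+tv_i)^{-1}\ge u_i-5t1.
\]
A $\sigma$-weak cluster point $b\in J$ of $(b_i)$ therefore satisfies $\re b\ge v-5t1$. As $t$ can be arbitrarily small, $v\in C$.
\end{proof}

\begin{corollary}\label{C:dom}
Let $A$ be a subdiagonal algebra. For every self-adjoint $u\in M$ and every $\varepsilon>0$ there is $a\in A$ with $\re a\ge u$ and $E(a)=E(u)+\varepsilon1$.
\end{corollary}

\begin{proof}
The space $J:=A\cap\ker E$ is a $\sigma$-weakly closed algebra. A positive normal functional $\rho$ vanishing on $J$ agrees with $\rho\circ E$ on $A$, hence on $A+A^*$, hence on $M$. So Lemma \ref{L:dom} gives $b\in J$ with $u-E(u)\le\re b+\varepsilon1$. Take $a:=b+E(u)+\varepsilon1$.
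\end{proof}

We shall use the following remark twice. If $(b_j)$ is a net of contractions in $M$, then
\begin{equation}\label{strong}
E(b_j)\to1\ \text{$\sigma$-weakly}\quad\Longrightarrow\quad b_j\to1\ \text{strongly}.
\end{equation}
Indeed, $E((1-b_j)^*(1-b_j))\le2(1-\re E(b_j))$. As $E$ is normal and faithful, every $\sigma$-weak cluster point of $(1-b_j)^*(1-b_j)$ is zero.

\begin{proof}[Proof of Theorem \ref{T:main} for subdiagonal algebras]
By (b), (c) and Proposition \ref{P:crit}, it is enough to check (2.2.1). Let $\varphi$ be a state that is normal on $A$, and let $u_i\searrow0$ be a net of positive contractions in $M$. For each $i$ and each $\varepsilon>0$ take $a_{i,\varepsilon}\in A$ for $u_i$ as in Corollary \ref{C:dom}. Then $b_{i,\varepsilon}:=(1+a_{i,\varepsilon})^{-1}$ is a contraction in $A$. Since $E$ is multiplicative on $A$,
\[
1\ge E(b_{i,\varepsilon})=\bigl((1+\varepsilon)1+E(u_i)\bigr)^{-1}\ge(1-\varepsilon)1-E(u_i).
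\]
By \eqref{strong}, $b_{i,\varepsilon}\to1$ as $i$ increases and $\varepsilon\to0$. Hence $\varphi(b_{i,\varepsilon})\to1$. On the other hand, \eqref{inv} gives $\re b_{i,\varepsilon}\le(1+u_i)^{-1}\le1-u_i/2$. Therefore $\varphi(u_i)\le2(1-\re\varphi(b_{i,\varepsilon}))\to0$, and $\varphi$ is normal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main} for flows]
Let $A=H^\infty(\alpha)$. Again we check (2.2.1).

Put $N:=L^\infty(\R)\mathbin{\bar\otimes}M$, acting on $L^2(\R,\cH)$, and let $B$ be the $\sigma$-weak closure of the algebraic tensor product $H^\infty(\R)\otimes M$. Integration against the Poisson kernel at $i$ is an expectation onto $1\otimes M$ which makes $B$ subdiagonal in $N$. So $B$ satisfies (2.2.3) by the case already proved. Passing to the circle and taking Fej\'er means, one sees that $f\in N$ lies in $B$ if and only if $(\mathrm{id}\otimes\omega)(f)\in H^\infty(\R)$ for all $\omega\in M_\star$.

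Write $\alpha_t=\operatorname{Ad}U_t$ and $(W\zeta)(t):=U_t\zeta(t)$. The unitary $W$ normalizes $N$, and $\pi(x):=W(1\otimes x)W^*$ is multiplication by $t\mapsto\alpha_t(x)$. With $e_\delta(t):=e^{i\delta t}$, put
\[
A(\delta):=\{x\in M:\pi(x)\in e_\delta B\}\qquad(\delta\ge0).
\]
Then $A(\delta)\subset A(0)=A$ and $A(\delta)A(\delta')\subset A(\delta+\delta')$. In particular $A$ is a $\sigma$-weakly closed unital algebra, and it contains the fixed point algebra $M^\alpha$. For $G\in L^1(\R)$ set $x_G:=\int G(t)\alpha_{-t}(x)\,dt$. The function $s\mapsto\omega(\alpha_s(x_G))$ is the convolution of $G$ with $s\mapsto\omega(\alpha_s(x))$. As $H^1(\R)*L^\infty(\R)\subset H^\infty(\R)$, we get
\begin{equation}\label{conv}
x_G\in A(\delta)\qquad(x\in M,\ G\in e_\delta H^1(\R)).
\end{equation}

\emph{Step 1. If $\nu\in M^\star$ annihilates $A$, then $\nu_s$ annihilates $A(\delta)$ for every $\delta>0$.}
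Choose a probability density $k$ on $\R$ whose Fourier transform is supported in $[-\delta,\delta]$, for instance a Fej\'er kernel. Regard $k$ as a normal state of $L^\infty(\R)$, and define a normal unital positive map
\[
\Phi:N\to M,\qquad\Phi(f):=(k\otimes\mathrm{id})(W^*fW).
\]
Then $\Phi\circ\pi=\mathrm{id}$ and $\Phi(g\otimes x)=x_{gk}$. Since $e_\delta k\in H^1(\R)$, we have $gk\in H^1(\R)$ for all $g\in e_\delta H^\infty(\R)$. So \eqref{conv} and normality give $\Phi(e_\delta B)\subset A$.

If $\sigma$ is a positive singular functional on $M$ and $(u_i)$ is as in (c), then $\pi(u_i)\searrow0$ and $\sigma(\Phi(1-\pi(u_i)))=0$. Thus $\sigma\circ\Phi$ is singular. By linearity $\nu_s\circ\Phi$ is singular, while $\nu_n\circ\Phi$ is normal. The functional $f\mapsto\nu(\Phi(e_\delta f))$ therefore annihilates $B$ and has singular part $f\mapsto\nu_s(\Phi(e_\delta f))$. By (2.2.3) the latter annihilates $B$ too. For $x\in A(\delta)$, taking $f=e_{-\delta}\pi(x)$ gives $\nu_s(x)=0$.

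\emph{Step 2.} Let $J\subset A$ be the $\sigma$-weak closure of $\bigcup_{\delta>0}A(\delta)$, which is an algebra. We claim that every hermitian $\rho\in M_\star$ vanishing on $J$ is $\alpha$-invariant. For self-adjoint $x$, the real bounded continuous function $t\mapsto\rho(\alpha_{-t}(x))$ annihilates $e_\delta H^1(\R)$ for all $\delta>0$ by \eqref{conv}. Hence it annihilates $H^1(\R)$. It is thus a real function in $H^\infty(\R)$, and so is constant. This proves the claim.

For each positive contraction $u\in M$ choose a $\sigma$-weak cluster point $\bar u$ of $T^{-1}\int_0^T\alpha_t(u)\,dt$ as $T\to\infty$. Then $\bar u$ is a positive contraction in $M^\alpha$, and $\rho(\bar u)=\rho(u)$ for all $\rho$ as in the claim. In particular a hermitian normal functional vanishing on $A$ is zero. This recovers the known fact \cite{LM} that $A+A^*$ is $\sigma$-weakly dense.

\emph{Step 3.} Let $\varphi$ be a state which agrees on $A$ with $\omega\in M_\star$, and put $\sigma:=\varphi_s$. Then $\sigma$ is positive, and it is normal on $A$ because it agrees there with $\omega-\varphi_n$. Step 1, applied to $\varphi-\omega$, now shows that $\sigma$ vanishes on $J$. Let $S$ be the set of positive normal functionals vanishing on $J$. Lemma \ref{L:dom}, applied to $v$ and $-v$, gives
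\begin{equation}\label{polar}
v=v^*,\quad\rho(v)=0\ \text{for all }\rho\in S\quad\Longrightarrow\quad\sigma(v)=0.
\end{equation}
By (c), choose $u_i\searrow0$ with $\sigma(u_i)=\sigma(1)$. Step 2 and \eqref{polar} yield $\sigma(\bar u_i)=\sigma(u_i)=\sigma(1)$. Let $v\in M^\alpha$ be a $\sigma$-weak cluster point of $(\bar u_i)$. Since $\sigma$ is normal on $A\supset M^\alpha$, we have $\sigma(v)=\sigma(1)$. But $\rho(\bar u_i)=\rho(u_i)\to0$ for $\rho\in S$, so $\rho(v)=0$. By \eqref{polar}, $\sigma(1)=\sigma(v)=0$. Thus $\varphi$ is normal.
\end{proof}

\section{Sharpness of the Result}

We first decide when the peak projection of a singular functional can be made null for all normal states at once.

Let $A$ be as in Theorem \ref{T:main}. Then $A\cap A^*$ contains an orthogonal family $(e_i)_{i\in I}$ of non-zero projections, each $\sigma$-finite in $M$, with sum $1$. In the subdiagonal case, decompose $1$ into $\sigma$-finite projections of $D$. These are $\sigma$-finite in $M$ because $E$ is faithful and normal. In the case of a flow, any non-zero invariant projection dominates a non-zero $\sigma$-finite projection $s$, and hence the invariant $\sigma$-finite projection $\bigvee_{t\in\mathbb{Q}}\alpha_t(s)$. So a maximal orthogonal family of non-zero invariant $\sigma$-finite projections will do. Fix such a family, and write $e_S:=\sum_{i\in S}e_i$ for $S\subset I$.

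The obstruction for $A=M$ was found and studied in \cite{BL18,BW}. What we add is that the subalgebra creates no further one.

\begin{theorem}\label{T:card}
Let $A$ be as in Theorem \ref{T:main}. The following are equivalent.
\begin{itemize}
\item[(3.1.1)] For every singular $\varphi\in M^\star$ there is a peak projection $p\le z_s$ for $A$ with $\langle|\varphi|,p\rangle=|\varphi|(1)$.
\item[(3.1.2)] The same holds with $M$ in place of $A$.
\item[(3.1.3)] If $\mu$ is a finitely additive probability measure, defined on all subsets of $I$ and vanishing on singletons, then $I$ is a countable union of $\mu$-null sets.
\end{itemize}
\end{theorem}

\begin{proof}
Clearly (3.1.1) implies (3.1.2). Assume (3.1.2), and let $\mu$ be as in (3.1.3). Choose unit vectors $\xi_i\in e_i\cH$ and put $\varphi(x):=\int_I(x\xi_i|\xi_i)\,d\mu(i)$. This state vanishes on $e_S$ for every finite $S$, so it is singular. By (b) there is an injective $r\in\cR(M)$ with $\varphi(r)=0$. The function $i\mapsto\re(r\xi_i|\xi_i)\ge\|r\xi_i\|^2$ is strictly positive and has integral zero. The sets on which it is at least $1/n$ are therefore null, and they cover $I$.

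Now assume (3.1.3). Since $|\varphi|$ is singular, it suffices to treat a singular state $\varphi$. Put $\mu(S):=\varphi(e_S)$ and $I_0:=\{i:\mu(\{i\})>0\}$. The set $I_0$ is countable, and the measure $S\mapsto\mu(S\setminus I_0)$ vanishes on singletons. Hence $I\setminus I_0$ is a disjoint union of $\mu$-null sets $S_1,S_2,\dots$. The positive contraction $d:=\sum_n2^{-n}e_{S_n}\in A$ satisfies $\varphi(d)=0$ and $\ker d=e_{I_0}\cH$.

As $e_{I_0}$ is $\sigma$-finite, there is a normal state $\psi$ whose support dominates $e_{I_0}$. By Theorem \ref{T:main} and (b), there is $r\in\cR(A)$ with $\varphi(r)=0$ and $\langle\psi,p(r)\rangle=0$. The last equality implies $\ker r\perp e_{I_0}\cH$. Put $r':=(r+d)/2\in\cR(A)$. Then $\varphi(r')=0$, and
\[
\ker r'=\ker(\re r+d)=\ker r\cap\ker d=\{0\}.
\]
So $p(r')$ is the required projection.
\end{proof}

\begin{remark}
Condition (3.1.3) fails if $I$ carries a countably additive probability measure, defined on all subsets and vanishing on singletons. In the other direction, suppose that it fails for some $\mu$. Then the $\sigma$-ideal generated by the $\mu$-null sets is proper and contains the singletons, and every disjoint family of sets outside it is countable. By Ulam's theorem \cite[Chapter 10]{J}, this forces the existence of a weakly inaccessible cardinal not exceeding $|I|$. Thus (3.1.1) holds whenever $|I|$ lies below every weakly inaccessible cardinal. In particular it holds when $|I|=\aleph_n$ for some $n$, and it is consistent with ZFC that it always holds.
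\end{remark}

Our two classes of algebras share the property that $A+A^*$ is $\sigma$-weakly dense. This property is not enough.

\begin{theorem}\label{T:ex}
There are a standard probability space $(\Omega,m)$, a $\sigma$-weakly closed unital subalgebra $A$ of $M=L^\infty(\Omega,m)$ with $A+A^*$ $\sigma$-weakly dense, and a singular state $\varphi$ of $M$, such that no peak projection $p\le z_s$ for $A$ satisfies $\langle\varphi,p\rangle=1$. In particular, all four conditions of Proposition \ref{P:crit} fail for $A$.
\end{theorem}

\begin{proof}
Let $\Omega$ be a countable product of copies of $\R$, with coordinates $y_0,y_1,\dots$, and let $m$ be the product of standard Gaussian measures $\gamma$. Choose real functions $g_n\in M$, $n\ge1$, such that $g_n$ depends only on $y_0,\dots,y_{n-1}$, $\sum_n\|g_n\|_\infty^2<\infty$, and the linear span of the $g_n$ is $\sigma$-weakly dense. For example, list small multiples of the indicators of the cylinders over rational boxes, inserting zeros so that each occurs late enough.

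Put $z_n:=g_n+iy_n$. For a finitely supported real sequence $\lambda$ let $w_\lambda:=\exp(\sum_n\lambda_nz_n)\in M$. Since $w_\lambda w_{\lambda'}=w_{\lambda+\lambda'}$, the $\sigma$-weakly closed span $A$ of these functions is a unital algebra. As $t\to0$ through real values,
\[
\re\frac{e^{tz_n}-e^{-tz_n}}{2t}=\frac{\sinh(tg_n)}{t}\cos(ty_n)\longrightarrow g_n
\]
boundedly and pointwise. Hence $A+A^*$ is $\sigma$-weakly dense.

Consider the Cameron--Martin--Girsanov densities with imaginary drift
\[
h_N:=\exp\Bigl(i\sum_{n=1}^Ng_ny_n+\frac12\sum_{n=1}^Ng_n^2\Bigr).
\]
They are uniformly bounded. The functions $g_ny_n$ are orthogonal in $L^2(m)$ and have square-summable norms, so $h_N$ converges in measure, and hence $\sigma$-weakly, to some $h\in M$. Let $E_0$ be the conditional expectation onto the algebra $M_0$ of functions of $y_0$. For real numbers $s$ and $g$,
\[
\int_\R e^{s(g+iy)}e^{igy+g^2/2}\,d\gamma(y)=e^{sg+g^2/2-(s+g)^2/2}=e^{-s^2/2}.
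\]
Integrating out $y_N,y_{N-1},\dots,y_1$ in this order, we get $E_0(h_Nw_\lambda)=\exp(-\sum_n\lambda_n^2/2)$ for all large $N$. By normality of $E_0$ it follows that $E_0(h)=1$ and that $E_0(hx)$ is constant for every $x\in A$.

Take a singular state $\sigma$ of $M_0$ and put $\varphi:=\sigma\circ E_0$. This state is singular by (c). Moreover $\varphi(h)=1$, and $\varphi(hx)=\int hx\,dm$ for $x\in A$. If $r\in\cR(A)$ and $\langle\varphi,p(r)\rangle=1$, then $\varphi(r^*r)=0$, and so
\[
\int h(1-r)^n\,dm=\varphi(h(1-r)^n)=\varphi(h)=1\qquad(n\ge1).
\]
Thus $(1-r)^n$ does not tend to $0$ $\sigma$-weakly, that is, $p(r)\not\le z_s$. Since $M$ has a faithful normal state, (2.2.2) fails.
\end{proof}

\section{First Applications: The Predual}

Put $A_\perp:=\{\omega\in M_\star:\omega|_A=0\}$, and identify $M_\star/A_\perp$ with the space of normal functionals on $A$. The proofs of uniqueness of the predual in \cite{U,BL18} go through property (X) of Godefroy and Talagrand. As noted in \cite{BL23}, that is a sequential criterion. We argue directly with nets instead, using a norm estimate in the spirit of Sakai's proof for von Neumann algebras and of \cite{DW}.

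\begin{theorem}\label{T:predual}
Let $A\subset M$ satisfy the conditions of Proposition \ref{P:crit}. If $Y\subset A^\star$ is a closed subspace such that the canonical map $A\to Y^\star$ is a surjective isometry, then $Y=M_\star/A_\perp$. In particular, every subdiagonal algebra and every $H^\infty(\alpha)$ has unique predual.
\end{theorem}

\begin{proof}
Take $y\in Y$ and extend it to $\nu\in M^\star$. We show that $\nu_s|_A=0$. Choose $q$ for $\nu_s$ as in \eqref{supp}, and consider the convex set $R:=\{r\in\cR(A):qr=0\}$. By (2.2.2), each vector of $\cH$ is orthogonal to $\ker r$, and so lies in the closure of $r\cH$, for some $r\in R$.

For a non-empty finite $F\subset R$ let $r_F\in R$ be the average of its elements. If $r\in F$, then $rr^*\le\re r\le|F|\re r_F$, and hence
\[
\|r^*(1-r_F)^n\|^2\le|F|\,\|r_F(1-r_F)^n\|.
\]
By \eqref{vn}, for each integer $k\ge1$ some power $c_{F,k}$ of $1-r_F$ makes the right side less than $1/k$. This gives a net $(c_j)$ of contractions in $A$, indexed by the pairs $(F,k)$, with
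\[
qc_j=q,\qquad\|r^*c_j\|\to0\quad(r\in R).
\]
It follows that $c_j^*\to0$ strongly, and so $c_j\to0$ $\sigma$-weakly. Fix a contraction $x\in A$. By \eqref{supp},
\begin{equation}\label{lim}
y(c_jx)=\nu_n(c_jx)+\nu_s(x)\longrightarrow\nu_s(x).
\end{equation}

Let $w\in A$ be a $\sigma(A,Y)$-cluster point of $(c_jx)$. Take $r\in R$ and $t>0$, and put $b:=rw$. Since $\|b^*c_jx\|\to0$, we have $\limsup_j\|c_jx+tb\|^2\le1+t^2\|b\|^2$. Closed balls are $\sigma(A,Y)$-closed, so
\[
\|w+tb\|^2\le1+t^2\|b\|^2.
\]
On the other hand,
\[
(w+tb)^*(w+tb)=w^*w+2t\,w^*(\re r)w+t^2b^*b\ge(2t+t^2)b^*b.
\]
Thus $2t\|b\|^2\le1$ for every $t>0$, and $rw=0$. The kernels of the elements of $R$ have zero intersection, so $w=0$. Such a cluster point exists by compactness, and \eqref{lim} now gives $\nu_s(x)=y(w)=0$.

We have proved that $Y\subset M_\star/A_\perp$. A proper closed subspace of $M_\star/A_\perp$ is annihilated by a non-zero element of $A$, so equality holds.
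\end{proof}

\begin{corollary}
For $A$ as in Theorem \ref{T:predual}, $M_\star/A_\perp$ is an $L$-summand of $A^\star$. Hence it has Pe\l czy\'nski's property {\rm(V$^*$)} and is weakly sequentially complete.
\end{corollary}

\begin{proof}
By (2.2.3), $\nu|_A\mapsto\nu_n|_A$ is a well-defined projection of $A^\star$ onto $M_\star/A_\perp$. Choosing $\nu$ with $\|\nu\|=\|\nu|_A\|$, we get
\[
\|\nu|_A\|=\|\nu_n\|+\|\nu_s\|\ge\|\nu_n|_A\|+\|\nu_s|_A\|.
\]
So it is an $L$-projection. By Pfitzner's theorem \cite{P}, a Banach space that is an $L$-summand of its bidual has property (V$^*$), which implies weak sequential completeness.
\end{proof}

\section{Second Applications: Maximality and Function Algebra Theory}

Maximality played no part in the preceding sections. We now show that it always holds.

\begin{theorem}\label{T:max}
Every subdiagonal algebra $A$ in a von Neumann algebra $M$ is maximal. More precisely, if $B$ is a subalgebra of $M$ containing $A$ and $E$ is multiplicative on $B$, then $B=A$.
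\end{theorem}

\begin{proof}
We may assume that $B$ is norm closed. Since $D\subset A$, it suffices to show that each $x\in B$ with $E(x)=0$ and $\|x\|\le1/4$ belongs to $A$. For $\varepsilon>0$, Corollary \ref{C:dom} gives $a_\varepsilon\in A$ with $\re a_\varepsilon\ge\re x$ and $E(a_\varepsilon)=\varepsilon1$. By (a),
\[
b_\varepsilon:=(1+a_\varepsilon-x)^{-1}
\]
is a contraction in $B$. Multiplicativity of $E$ on $B$ gives $E(b_\varepsilon)=(1+\varepsilon)^{-1}1$. So $b_\varepsilon\to1$ strongly as $\varepsilon\to0$, by \eqref{strong}.

Since $\re(1+a_\varepsilon)\ge3/4$, the inverse of $1+a_\varepsilon$ lies in $A$. From the identity $1+a_\varepsilon=(1+xb_\varepsilon)b_\varepsilon^{-1}$ and the Neumann series we obtain
\[
(1+a_\varepsilon)^{-1}=b_\varepsilon(1+xb_\varepsilon)^{-1}\longrightarrow(1+x)^{-1}
\]
strongly and boundedly. Hence $(1+x)^{-1}\in A$. This element is within $1/3$ of $1$, so its inverse $1+x$ lies in $A$ as well.
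\end{proof}

Thus the maximality hypothesis in \cite{BL18} and in the related literature is redundant. In particular, by \cite{JOS}, every subdiagonal algebra in a $\sigma$-finite von Neumann algebra is invariant under the modular group of each faithful normal state $\psi$ with $\psi\circ E=\psi$.

We finish with the function-algebraic consequences of Theorem \ref{T:main}. For maximal subdiagonal algebras, compare \cite{BL07,U,BL18,BL23}, whose deductions we follow.

\begin{theorem}
Let $A$ be a subdiagonal algebra, or the analytic algebra of a flow, in any von Neumann algebra $M$.
\begin{itemize}
\item[(5.2.1)] If $\nu\in M^\star$ annihilates $A$, then so do $\nu_n$ and $\nu_s$.
\item[(5.2.2)] Every normal functional on $A$ has exactly one norm-preserving extension to $M$, and this extension is normal.
\item[(5.2.3)] The unit ball of $A+A^*$ is $\sigma$-weakly dense in the unit ball of $M$.
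\end{itemize}
\end{theorem}

\begin{proof}
Assertion (5.2.1) and the normality in (5.2.2) follow from Theorem \ref{T:main} and Proposition \ref{P:crit}. For uniqueness, let $\omega_1,\omega_2$ be norm-preserving extensions of a normal functional of norm one on $A$. Write $\omega_j=(\,\cdot\,\xi_j|\eta_j)$ with unit vectors $\xi_j,\eta_j$. By compactness there is a contraction $a\in A$ with $\omega_1(a)=\omega_2(a)=1$. Then $a\xi_j=\eta_j$ and $a^*\eta_j=\xi_j$, so that
\[
\omega_j(ax)=(x\xi_j|\xi_j),\qquad\omega_j(x)=(a^*x\xi_j|\xi_j)\qquad(x\in M).
\]
By the first formula, the vector states of $\xi_1$ and $\xi_2$ agree on $A$, hence on $A+A^*$, hence on $M$. The second formula gives $\omega_1=\omega_2$.

For (5.2.3), let $\omega\in M_\star$ and let $\varphi$ be a norm-preserving extension of $\omega|_{A+A^*}$. Apply (5.2.1) to $\varphi-\omega$ and to its adjoint. We find that $\varphi_n-\omega$ annihilates $A+A^*$, so $\varphi_n=\omega$. Therefore $\|\omega|_{A+A^*}\|=\|\varphi\|\ge\|\omega\|$, and the bipolar theorem completes the proof.
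\end{proof}

\begin{remark}
Clou\^atre and Hartz \cite{CH} left open whether the Gleason--Whitney property of an inclusion, whose larger algebra has a Lebesgue decomposition, forces a compatible Lebesgue decomposition of the smaller algebra. By \cite[\S2]{CH}, such compatibility amounts to the F.~and M.~Riesz property. So the implication (2.2.4)$\Rightarrow$(2.2.3) answers their question affirmatively for $\sigma$-weakly closed unital subalgebras of von Neumann algebras.
\end{remark}

\end{document}
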